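\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}

\title[Determination of the density and the stiffness tensor]{Determination of the density and the stiffness tensor in the anisotropic elastic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

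\begin{document}
\begin{abstract}
We prove that the local Dirichlet-to-Neumann map of the elastic wave equation determines the density and all components of the stiffness tensor, in any dimension $n\geq2$, when the coefficients belong to a certain non-quasianalytic Denjoy--Carleman class. No material symmetry, genericity, smallness or condition on the rays is assumed.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with smooth boundary. Elastic waves in $\Omega$ satisfy
\begin{equation}\label{elastic}
(Pu)_i=\rho\,\partial_t^2u_i-\sum_{jk\ell}\partial_j(c_{ijk\ell}\partial_\ell u_k)=0 .
\end{equation}
We call $\m=(\rho,c)$ a \emph{medium} if its components are real and, on $\overline\Omega$,
\begin{equation}\label{medium}
\rho>0,\qquad c_{ijk\ell}=c_{jik\ell}=c_{k\ell ij},\qquad \sum c_{ijk\ell}e_{ij}e_{k\ell}>0\ \text{ for real symmetric }e\neq0 .
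\end{equation}
For $n=3$ a medium consists of $22$ functions. Let $\Sigma\subset\partial\Omega$ be open and nonempty. For $f\in C_c^\infty((0,T)\times\Sigma)$ solve
\[
\begin{cases}
Pu=0&\text{in }(0,T)\times\Omega,\\
u=f&\text{on }(0,T)\times\partial\Omega,\\
u=\partial_tu=0&\text{at }t=0,
\end{cases}
\]
and define the local Dirichlet-to-Neumann map by
\[
\Lambda^{\Sigma,T}_{\m}:f\mapsto\sum_{jk\ell}\nu_jc_{ijk\ell}\partial_\ell u_k\big|_{(0,T)\times\Sigma},
\]
with $\nu$ the exterior unit normal. The inverse problem, which models seismic imaging of an anisotropic Earth, is to find $\m$ from $\Lambda^{\Sigma,T}_\m$.\\

The wave speeds are the square roots of the eigenvalues of the Christoffel matrix
\[
\Gamma_{ik}(x,\xi)=\rho(x)^{-1}\sum_{j\ell}c_{ijk\ell}(x)\xi_j\xi_\ell .
\]
In an isotropic medium there are two speeds, $c_P>c_S$, each associated with a Riemannian metric. In general the eigenvalues cross, are not smooth in $\xi$ and need not be convex. The usual reduction to travel times and ray transforms is then unavailable.

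For the scalar wave equation, the boundary control method \cite{BK,KKL} and Tataru's unique continuation theorem \cite{Tataru} give uniqueness without conditions on the rays. That method locates points by means of a single wave speed. For elasticity, even in the isotropic case, it gives controllability in the region filled by the slow waves \cite{BL}, and this does not by itself locate points.

For isotropic media, the speeds and the density were determined under simplicity or convex foliation conditions in \cite{R1,R2,SUV,Bh}. Zhai \cite{Zhai} removed the restriction $\lambda\neq2\mu$ on the Lam\'e parameters from the results on the density. After the solution of the static isotropic problem \cite{OpenAI}, Diao, Dong, Durdiev and Zhou \cite{DDDZ} removed the geometric conditions for $n=3$ and $\Sigma=\partial\Omega$.

For anisotropic media much less is known. De Hoop, Nakamura and Zhai \cite{dHNZ} treat piecewise analytic media that are transversely isotropic or orthorhombic. General tensors are treated in \cite{dHNZ,CNO} when they are piecewise constant. Some parameters of a smooth transversely isotropic medium are recovered from travel times in \cite{dHUV}. Ilmavirta, Salo, Schl\"uter and Windisch \cite{ISSW} determine the boundary values of generic media, as a step towards the conjecture, recalled there, that generic media are determined in the interior.\\

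In this work we prove interior uniqueness for all tensors satisfying \eqref{medium}, under a regularity assumption. For $s>0$ let $\E^s$ be the class of smooth functions $a$ such that on every compact set
\[
|\partial^\alpha a|\leq C^{k+1}\,k!\,\big(\log(e+k)\big)^{sk},\qquad k=|\alpha| .
\]
This class is stable under products, reciprocals, derivatives and analytic changes of variables. For $s>1$ it is not quasianalytic \cite[Section 1.3]{Ho}. It contains partitions of unity and is dense in $C^\infty$. In particular, a medium of class $\E^s$ can be changed in an arbitrarily small ball, so its Taylor series at the boundary says nothing about the interior.

We can now state our theorem.

\begin{theorem}\label{main}
For every $n\geq2$ there is $s=s(n)>1$ with the following property. Let $\m_1,\m_2$ be media of class $\E^s$ in a neighborhood of $\overline\Omega$. Let $g$ be a smooth Riemannian metric on $\overline\Omega$ with $\Gamma_j(x,\xi)\geq|\xi|_g^2I$ for $j=1,2$. If $\Lambda^{\Sigma,T}_{\m_1}=\Lambda^{\Sigma,T}_{\m_2}$, then
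\[
\rho_1(x)=\rho_2(x),\quad c_1(x)=c_2(x)\qquad\text{for all $x\in\Omega$ with }\dist_g(x,\Sigma)<T/2 .
\]
\end{theorem}

The metric $g$ only expresses a lower bound for the wave speeds. A large multiple of the Euclidean metric is always admissible.

\begin{corollary}
Under the same assumptions, if $T>2\sup_{x\in\Omega}\dist_g(x,\Sigma)$, then $\m_1=\m_2$ on $\overline\Omega$.
\end{corollary}

\begin{remark}
The wave speeds may have arbitrary and varying multiplicities, and rays may be trapped. For example, the medium may be isotropic in one region and fully anisotropic in another.
\end{remark}

\begin{remark}
We do not prove the theorem for all $C^\infty$ media, so it does not contain the isotropic results \cite{Zhai,DDDZ}. Our proof needs unique continuation, which can fail for smooth elliptic operators with multiple complex characteristics \cite{Plis}. The number $s(n)$ depends on a \L ojasiewicz exponent that we do not compute. An explicit non-quasianalytic class covered in every dimension is defined by the bounds $C^{k+1}k!(\log k)^k(\log\log k)^{2k}$, $k\geq3$.
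\end{remark}

The proof starts as in the boundary control method. Equal data give a unitary operator $I+B$ intertwining the two elasticity operators; compare \cite{BL,DDDZ}. As in Gel'fand--Levitan theory, the kernel of $B$ solves a system in $2n$ variables, with source $\m_2-\m_1$ on the diagonal. We study this system at a boundary point of the support of $\m_2-\m_1$. With frozen coefficients, the Laplace transform of the kernel is holomorphic in a strip, and we show that the vanishing of its residues forces the source to vanish. The constants in this argument grow only polynomially with the ratio of the tangential frequency to the rate of decay. In the class $\E^s$, along a suitable sequence of decay rates $\tau$, this ratio is a small power of $\log\tau$, while freezing the coefficients costs only $O((\log\tau)^{-1/4})$.

Section \ref{sec:hom} treats homogeneous media and boundary determination. Section \ref{sec:est} proves an estimate for general systems with coefficients in $\E^s$. Section \ref{sec:main} proves Theorem \ref{main}. The proofs of all lemmas are in the appendix.

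\section{Reflection in a homogeneous medium}\label{sec:hom}
Write $x=(x',x_n)$. Dot products are complex bilinear. Let $\V$ be the complex vector space of pairs $v=(\dot\rho,\dot c)$, where $\dot c$ has the symmetries in \eqref{medium}. Put
\[
v[u,u']=\sum\dot c_{ijk\ell}\,\partial_ju_i\,\partial_\ell u'_k+\dot\rho\,u\cdot u',\qquad \dot c(\xi,\eta)_{ik}=\sum_{j\ell}\dot c_{ijk\ell}\xi_j\eta_\ell .
\]
Let $(\rho,c)$ be a constant medium, $k\in\R^{n-1}$ and $f\in\C^n$. By coercivity, $\Div(c\nabla u)=\rho u$ has exactly one solution of the form $e^{\ii k\cdot x'}\phi(x_n)$ that decays as $x_n\to+\infty$ and has $\phi(0)=f$. It can be written as
\[
u_{k,f}=e^{\ii k\cdot x'}e^{-x_n\mathsf N(k)}f ,
\]
where $\mathsf N(k)$ is real analytic in $k$ and has its spectrum in the open right half-plane.

\begin{lemma}\label{lem:half}
Let $u^j_{k,f}$ be these solutions for constant media $\m_j$, $j=1,2$. Assume either that $\m_1=\m_2$ and $v\in\V$, or that $v=\m_2-\m_1$. If $v[u^1_{k,f},u^2_{-k,f'}]=0$ at $x_n=0$ for all $f,f'$ and all small $k$, then $v=0$.
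\end{lemma}

This gives boundary determination.

\begin{lemma}\label{lem:bdry}
If two smooth media have the same map $\Lambda^{\Sigma,T}$, then their difference vanishes to infinite order on $\Sigma$.
\end{lemma}

In the interior we need a version of Lemma \ref{lem:half} for perturbations that oscillate tangentially. To allow for changes of coordinates, let $\pi=(\rho,c,J)$ consist of a constant medium and a matrix $J\in GL_n(\R)$. For $n\times n$ matrices $B$ and $v\in\V$ define
\begin{equation}\label{pq}
\begin{split}
p_\pi(\xi,\eta)B&=\Gamma(J\xi)B-B\,\Gamma(J\eta),\\
q_\pi(\xi,\eta)v&=\rho^{-1}\big(\dot c(J\xi,J\eta)+\dot\rho\,\Gamma(J\eta)\big).
\end{split}
\end{equation}
Let $\kappa\in\C^n$ with $\kappa'\in\ii\R^{n-1}$ and $\re\kappa_n>0$. We evaluate \eqref{pq} at
\begin{equation}\label{line}
\xi=(\xi',a),\qquad\eta=\kappa-\xi,\qquad\xi'\in\ii\R^{n-1},\quad a\in\C .
\end{equation}
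A \emph{probe} consists of a vector $\xi'\in\ii\R^{n-1}$, a closed disc $\D\subset\C$, an integer $0\leq l<2n^2$ and a matrix position $(i,k)$. It is \emph{regular} at $(\pi,\kappa)$ if $\D$ lies in the strip $0<\re a<\re\kappa_n$ and $\det p_\pi\neq0$ on $\partial\D$. It then defines the linear form
\begin{equation}\label{probe}
v\mapsto\frac1{2\pi\ii}\oint_{\partial\D}a^l\,(p_\pi^{-1}q_\pi v)_{ik}\,\mathrm da .
\end{equation}
These forms vanish at $v$ for all $l,i,k$ exactly when $p_\pi^{-1}q_\pi v$ has no pole in $\D$, because $\det p_\pi$ has degree at most $2n^2$. Fix a basis of $\V$. A system of $\dim\V$ regular probes defines a square matrix $\M(\pi,\kappa)$, holomorphic in $\kappa_n$.

\begin{lemma}\label{lem:probe}
There are integers $N,j_0$, depending only on $n$, such that the following holds for all large $R$. Suppose that $R^{-1}\leq\rho,c\leq R$, that $|J|,|J^{-1}|,|\kappa|\leq R$, and that $\re\kappa_n\geq1/2$. Then there is a system of probes such that, at $(\pi,\kappa)$,
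\begin{enumerate}
\item $|\xi|\leq R^N$ and $R^{-N}\leq\re a\leq\re\kappa_n-R^{-N}$ on each disc;
\item $|\det p_\pi|\geq R^{-N}$ on the boundary of each disc;
\item $|\partial_{\kappa_n}^j\det\M|\geq R^{-N}$ for some $0\leq j\leq j_0$.
\end{enumerate}
\end{lemma}

Here the bounds on $c$ refer to the quadratic form in \eqref{medium}.

\section{A Carleman type estimate and related results}\label{sec:est}
We use an FBI transform (cf. \cite{Sj}). The characteristic set is avoided by the maximum principle, an idea that goes back to the division lemma of Ehrenpreis and Malgrange \cite[Section 7.3]{Ho}.

Let $1<s<s'<3/2$ and $w(r)=r(\log(r+e^3))^{-s'}$. This function is increasing, concave and subadditive. If $a\in\E^s$ has compact support $K$, integration by parts gives, for every $A>0$,
\begin{equation}\label{PW}
\Big|\int a(Y)e^{\zeta\cdot Y}\mathrm dY\Big|\leq C_A\exp\Big(\max_{Y\in K}\re\zeta\cdot Y-Aw(|\zeta|)\Big).
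\end{equation}
For a large parameter $\tau$ put
\[
\varepsilon=\frac{w(\tau)}\tau,\qquad M=(\log\tau)^{2(s'-1)},\qquad h=(\log\tau)^{-1/4},\qquad\omega(r)=\frac{w(\tau r)}{w(\tau)} .
\]
Then $\varepsilon M\leq h^2$ and $\min\{r,1\}\leq\omega(r)\leq\max\{r,1\}$. On $[1,\infty)$ we have $0\leq\omega'\leq1$ and $|\omega''|\leq C$. If $K\geq1$ is bounded by a fixed power of $M$, then $\omega(r)\leq K$ implies $r\leq2K$ for large $\tau$.

From now on $N$ denotes exponents that may change from line to line. They depend only on the dimension and on the order and size of the systems, and not on $s$, $s'$, $\tau$ or the coefficients. The same holds for the exponent in the phrase ``a power of $M$''. Finitely many exponents occur, and we choose $s'$ so close to $1$ that for all of them
\begin{equation}\label{choice}
hM^N\to0\qquad(\tau\to\infty).
\end{equation}
Any $s\in(1,s')$ will then serve in Theorem \ref{main}. Constants $C$ are independent of $\tau$.

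Fix a nonempty set $I\subset\{1,\dots,d\}$. Put $t(\zeta)=\sum_{j\in I}\re\zeta_j$ and
\[
\mathcal Z=\{\zeta\in\C^d:\ \re\zeta_j\geq0\text{ for }j\in I,\ \re\zeta_j=0\text{ for }j\notin I,\ t(\zeta)\leq2\}.
\]
Let $u$ be a vector-valued distribution with compact support in $\{Y\in\R^d:Y_j\geq0\text{ for }j\in I\}$. For $(X,\zeta)\in\R^d\times\mathcal Z$ define
\[
\T u(X,\zeta)=\big\langle u,e^{-\tau\zeta\cdot Y-\tau|Y-X|^2/2}\big\rangle,\qquad
\phi_u=\frac{\log|\T u|+\tau\delta_\tau t(\zeta)}{w(\tau)} .
\]
Here $|\T u|$ is the maximum norm, and the real numbers $\delta_\tau$ are chosen in the next lemma. Since $u$ has finite order, for fixed $\delta>0$, large $\tau$ and $|\zeta|\leq\tau$,
\begin{equation}\label{far}
\begin{aligned}
|\T u|&\leq e^{-\tau\dist(X,\supp u)^2/4}&&\text{if }\dist(X,\supp u)\geq\delta,\\
|\T u|&\leq e^{-\tau\delta/8}&&\text{if }t(\zeta)\geq\tfrac14\text{ and }\min_{j\in I}Y_j\geq\delta\text{ on }\supp u .
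\end{aligned}
\end{equation}

\begin{lemma}\label{lem:scale}
Suppose that $0\in\supp u$. There are a sequence $\tau\to\infty$ and numbers $\delta_\tau\to0$ such that
\begin{equation}\label{upper}
\phi_u\leq M+\tfrac58\,\omega(|\im\zeta|)\qquad\text{on }\R^d\times\mathcal Z,
\end{equation}
and $\phi_u\geq\omega(|\im\zeta|)-1$ at some point with $t(\zeta)=1$. The bound \eqref{upper} also holds with the Gaussian factor omitted from $\T u$.
\end{lemma}

We work along this sequence, and use the same $\delta_\tau$ for all components of $u$. A continuous function $\Phi$ on $\R^d\times\mathcal Z$, depending on $\tau$, is a \emph{weight} if $\Phi\geq-C$ and
\begin{equation}\label{weight}
|\Phi(X,\zeta+\ii k)-\Phi(X',\zeta)|\leq C\big(|X-X'|+\min\{|k|,\omega(|k|)\}\big),\qquad k\in\R^d .
\end{equation}
Adding a uniformly bounded and uniformly Lipschitz function to a weight gives a weight. Write $E_\Phi=\exp(w(\tau)\Phi-\tau\delta_\tau t(\zeta))$, so that $\phi_u\leq\Phi$ means $|\T u|\leq E_\Phi$. Note that $E_\Phi\geq e^{-o(\tau)}$.

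With $\langle k\rangle=(1+|k|^2)^{1/2}$, the basic weight is
\[
\Phi_0(\zeta)=100M\,(t(\zeta)-1)^2+\omega(\langle\im\zeta\rangle).
\]
By Lemma \ref{lem:scale},
\begin{equation}\label{base}
\begin{gathered}
\sup(\phi_u-\Phi_0)\geq-2,\\
\phi_u-\Phi_0\geq-10\quad\Longrightarrow\quad|\zeta|\leq6M,\quad|t(\zeta)-1|\leq\tfrac19 .
\end{gathered}
\end{equation}

The next lemma freezes the coefficients. Principal symbols are formed by substituting $\zeta$ for $\partial$.

\begin{lemma}\label{lem:freeze}
Let $\mathsf P$ be a matrix differential operator of order $m$, with compactly supported coefficients in $\E^s$ and principal symbol $p$. If $\Phi$ is a weight and $\phi_u\leq\Phi$ everywhere, then for $X$ in a bounded set
\[
\big|\tau^{-m}\T(\mathsf Pu)-p(X,\zeta)\T u\big|\leq C\varepsilon\langle\zeta\rangle^mE_\Phi .
\]
\end{lemma}

The following lemma moves a maximum point away from a zero set by a small change of the weight.

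\begin{lemma}\label{lem:push}
Let $\mathcal S\subset\R^{d'}\times\C$ be closed. Let $f:\mathcal S\to[-\infty,\infty)$ be upper semicontinuous, with a finite maximum at $(y_0,z_0)$. Put
\[
\mathcal B=\{|y-y_0|\leq1/R,\ |z-z_0|\leq1/R\}.
\]
Assume that $\mathcal S\cap\mathcal B$ is a union of discs $\{y\}\times\{|z-z_0|\leq1/R\}$, on each of which $f+R|z|^2$ is subharmonic or identically $-\infty$. Let $D$ be smooth on $\mathcal B$ and holomorphic in $z$, with derivatives of order at most $j+2$ bounded by $R$, and with $|\partial_z^jD(y_0,z_0)|\geq1/R$.

If $R$ is large enough, depending on $d'$ and $j$, there is a smooth $\psi$ supported in $\mathcal B$, with
\[
0\leq\psi\leq1/R,\qquad|\nabla\psi|\leq1,\qquad|\nabla^2\psi|\leq R^{7^j},
\]
such that $f+\psi$ attains its maximum over $\mathcal S$ at a point of $\mathcal B$ where $|D|\geq R^{-7^j}$.
\end{lemma}

These lemmas give an estimate that requires nothing of the complex characteristics.

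\begin{proposition}\label{prop:est}
Let $u=(B,v)$ be as in Lemma \ref{lem:scale}, and suppose that $\mathsf PB=\mathsf Qv+\mathsf r$. Here $\mathsf P,\mathsf Q$ are operators of order $m$ as in Lemma \ref{lem:freeze}, $\mathsf P$ is square, and $\mathsf r$ has compact support in $\{Y_j>0\text{ for }j\in I\}$. Assume that $\det p(X,e_j)\neq0$ for $X\in\supp u$ and $j\in I$. Let $R\geq M$ be a power of $M$. Let $\Phi$ be a weight whose second derivatives in $\zeta$ are bounded by $R$, and such that
\begin{equation}\label{confine}
\phi_B-\Phi\geq-10\quad\Longrightarrow\quad|\zeta|\leq R,\quad|t(\zeta)-1|\leq\tfrac34 .
\end{equation}
Then for large $\tau$
\begin{equation}\label{carleman}
\sup(\phi_B-\Phi)\leq\max\big\{-8,\ \sup(\phi_v-\Phi)+2/R\big\}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $S=\sup(\phi_B-\Phi)$ exceeds the right side. By \eqref{confine} and \eqref{far}, the supremum is attained at a point with $\dist(X,\supp u)=o(1)$. Choose $j\in I$ with $\re\zeta_j\geq1/(4d)$ at this point. The function $\phi_B$ is subharmonic in $\zeta_j$. The function $\det p$ is a polynomial in $\zeta_j$ whose leading coefficient $\det p(X,e_j)$ is bounded away from zero.

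Apply Lemma \ref{lem:push} with $z=\zeta_j$, $D=\det p$ and a power of $R$ in place of $R$. We obtain $0\leq\psi\leq1/R$ such that $\phi_B-\Phi+\psi$ attains its maximum $S'\geq S$ at a point where $|\det p|\geq R^{-N}$. This point satisfies the conclusion of \eqref{confine}. For the weight $\Phi'=\Phi-\psi+S'$ we have $\phi_B\leq\Phi'$, with equality at this point, and $\phi_v\leq\Phi'-1/R$. By Lemma \ref{lem:freeze} and \eqref{far}, at this point
\[
R^{-N}E_{\Phi'}\leq|p\,\T B|\leq CR^m\big(\varepsilon+e^{-w(\tau)/R}\big)E_{\Phi'}+e^{-\tau/C}.
\]
This contradicts \eqref{choice}, because $\varepsilon\leq h$ and $E_{\Phi'}\geq e^{-o(\tau)}$.
\end{proof}

Holmgren's theorem was extended to quasianalytic coefficients by F\"urd\"os \cite{Fu}. We need it in $\E^s$, where it follows from the case $v=0$.

\begin{proposition}\label{prop:holm}
Let $\mathsf P$ be a square system with coefficients in $\E^s$, where $s>1$ is close enough to $1$, depending on the dimension, order and size. A distribution solution of $\mathsf Pu=0$ that vanishes on one side of a noncharacteristic $C^2$ hypersurface vanishes near that hypersurface.
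\end{proposition}

\begin{proof}
After a polynomial change of variables, we may assume that $\supp u\subset\{Y_d\geq|Y'|^2\}$ near $0$ and that $\det p(0,e_d)\neq0$. Cut off $u$ and the coefficients near $0$. Then $\mathsf Pu$ has compact support in $\{Y_d>0\}$. If $0\in\supp u$, apply Proposition \ref{prop:est} with $I=\{d\}$, $B=u$, $v=0$, $\Phi=\Phi_0$ and $R=M^2$. The result contradicts \eqref{base}.
\end{proof}

If $\Gamma(x,\xi)\geq|\xi|_g^2I$, every hypersurface that is timelike for $-\mathrm dt^2+g$ is noncharacteristic for $P$. The standard deformation of timelike hypersurfaces along a path, which turns local uniqueness into the Holmgren--John theorem (see \cite{KKL}), therefore gives the following for media of class $\E^s$.

\medskip
\noindent(UC)\quad\emph{Let $O_0\subset O$ be open. Suppose that $Pu=0$ in $(t_0-t_1,t_0+t_1)\times O$ and that $u=0$ in $(t_0-t_1,t_0+t_1)\times O_0$. Then $u=0$ near $(t_0,x)$ whenever $x$ is joined to $O_0$ by a path in $O$ of $g$-length less than $t_1$.}

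\section{Intertwining kernels and proof of the main theorem}\label{sec:main}
Let $A_j=-\rho_j^{-1}\Div(c_j\nabla\,\cdot\,)$. We identify operators with their Schwartz kernels. The theorem will follow from a local statement.

\begin{proposition}\label{prop:local}
Let $\m_1,\m_2$ be media of class $\E^s$ in an open set $\mathcal N$. Let $\mathcal O$ be an open ball, $x_0\in\mathcal N\cap\partial\mathcal O$ and $F=\mathcal N\setminus\mathcal O$. Assume that $\m_1=\m_2$ in $\mathcal N\cap\mathcal O$, and that a matrix distribution $B$ on $\mathcal N\times\mathcal N$ satisfies
\begin{enumerate}
\item $A_2(I+B)=(I+B)A_1$;
\item $\supp B\subset F\times F$;
\item $\supp B$ contains no point $(x,x_0)$ or $(x_0,x)$ with $x\neq x_0$.
\end{enumerate}
Then $\m_1=\m_2$ near $x_0$.
\end{proposition}

\begin{proof}
Put $V=(\dot\rho,\dot c)=\m_2-\m_1$ and $v=V(x)\delta(x-y)$. By (1),
\[
A_2B-BA_1=\rho_2^{-1}\big(\Div\dot c\nabla+\dot\rho A_1\big).
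\]
The $(i,k)$ entry of the kernel of $\Div\dot c\nabla$ is $-\sum\partial_{x_j}\partial_{y_\ell}(\dot c_{ijk\ell}\delta(x-y))$. The kernel of $\dot\rho A_1$ is obtained by applying the transpose of $A_1$, in $y$, to $\dot\rho\,\delta(x-y)I$. Thus $\mathsf PB=\mathsf Qv$ for second order operators with coefficients in $\E^s$.

Make a polynomial change of the independent variable, with Jacobian determinant one and the same for $x$ and $y$, so that $x_0=0$ and $F\subset\{x_n\geq|x'|^2\}$ near $0$. Let $J(x)$ be its transposed Jacobian matrix. After a common change of sign, the principal symbols are
\[
\begin{split}
pB&=\Gamma_2(x,J(x)\xi)B-B\,\Gamma_1(y,J(y)\eta),\\
qV&=\rho_2(x)^{-1}\big(\dot c(J(x)\xi,J(y)\eta)+\dot\rho\,\Gamma_1(y,J(y)\eta)\big).
\end{split}
\]
Multiply $B$ and $v$ by $\chi(x)\chi(y)$, where $\chi$ is a cutoff equal to one near $0$, and keep the names $B,v,V$. Also cut off the coefficients away from the supports. Then $\mathsf PB=\mathsf Qv+\mathsf r$. By (2) and (3), $\mathsf r$ has compact support in $\{x_n>0,\ y_n>0\}$. The symbol $p$ is invertible at $(\xi,\eta)=(e_n,0)$ and at $(0,e_n)$.

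Suppose that $0\in\supp V$. Then Section \ref{sec:est} applies to $u=(B,v)$, with $d=2n$ and $I=\{n,2n\}$. Write
\[
X=(X_1,X_2),\qquad\zeta=(\xi,\eta),\qquad z=\tfrac12(X_1+X_2),\qquad\kappa=\xi+\eta .
\]
Then $t(\zeta)=\re\kappa_n$ and
\[
\T v=e^{-\tau|X_1-X_2|^2/4}G(z,\kappa),\qquad G(z,\kappa)=\int V(x)e^{-\tau\kappa\cdot x-\tau|x-z|^2}\mathrm dx .
\]
Let $\phi_V(z,\kappa)$ and $\Psi_0(\kappa)$ be the values of $\phi_v$ and $\Phi_0$ at $X=(z,z)$, $\zeta=(\kappa/2,\kappa/2)$. At a general point, $\phi_v\leq\phi_V$ and $\Psi_0\leq\Phi_0$. Hence \eqref{base} and Proposition \ref{prop:est}, with $R=M^2$, give
\begin{equation}\label{Vlarge}
\sup(\phi_V-\Psi_0)\geq-3 .
\end{equation}

\emph{Step 1. The two media are close at points near the maximum.} We claim that
\begin{equation}\label{close}
\phi_V(z,\kappa)-\Psi_0(\kappa)\geq-4\quad\Longrightarrow\quad z=o(1),\quad|\m_2(z)-\m_1(z)|\leq Ch .
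\end{equation}
Completing the square in $G$ gives
\[
\varepsilon\phi_V(z,\kappa)=\varepsilon\phi_V(z-he_n,\kappa-2he_n)+h^2-2h(z_n-\delta_\tau).
\]
The left side is at least $-4\varepsilon$. By \eqref{upper} and \eqref{base}, the first term on the right is at most $C\varepsilon M\leq Ch^2$. Thus $z_n\leq\delta_\tau+Ch$. By \eqref{far}, $\dist(z,\supp V)=o(1)$. It follows that $z=o(1)$, so $\chi=1$ near $z$.

Let $\widetilde V$ be the convolution of $V$ with the normalized Gaussian proportional to $e^{-\tau|x|^2/h}$. With $\kappa=e_n+\ii k$, Fourier inversion gives
\[
\widetilde V(x)=\Big(\frac\tau{2\pi}\Big)^n\int_{\R^n}\Big(\int V(y)e^{-\tau\kappa\cdot y}\mathrm dy\Big)e^{\tau\kappa\cdot x+\tau h\,\kappa\cdot\kappa/4}\,\mathrm dk .
\]
By Lemma \ref{lem:scale}, the inner integral is at most $\exp\big(\tau(-\delta_\tau+h^2+\varepsilon+\varepsilon|k|)\big)$. So $|\widetilde V(x)|\leq e^{\tau(x_n-\delta_\tau+h)}$ for large $\tau$. Since $V$ is Lipschitz, $|V|\leq C\tau^{-1/2}$ on $\{x_n\leq\delta_\tau-2h\}$, and therefore $|V(z)|\leq Ch$. This proves \eqref{close}.

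\emph{Step 2. Choice of the probes.} The supremum in \eqref{Vlarge} is attained at a point $(z^0,\kappa^0)$. Put $\pi(z)=(\rho_1(z),c_1(z),J(z))$. Take the system of probes given by Lemma \ref{lem:probe} at $(\pi(z^0),\kappa^0)$, with $R=M^2$.

There is a power $R_1$ of $M$ with the following two properties on the box of radius $1/R_1$ about $(z^0,\kappa^0)$. The bounds (1) and (2) of Lemma \ref{lem:probe} hold there up to a factor $2$. The derivatives of $\det\M(\pi(z),\kappa)$ of order at most $j_0+2$ are bounded by $R_1$, as one sees by differentiating \eqref{probe}.

Apply Lemma \ref{lem:push} to $\phi_V-\Psi_0$ in the variable $\kappa_n$, with $D=\det\M$. We obtain $\Psi=\Psi_0-\psi(z,\kappa)\geq0$ and a point $(z^1,\kappa^1)$ in the box where $\phi_V-\Psi$ attains its maximum $S\geq-3$. Put $V_1=G(z^1,\kappa^1)\neq0$. For some power $R_2\geq M^2$ of $M$,
\begin{equation}\label{lower}
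|\M(\pi(z^1),\kappa^1)V_1|\geq R_2^{-1}|V_1| .
\end{equation}
Enlarge $R_2$ so that it bounds the second derivatives of $\Psi$. We may also assume that, at $(\pi(z^1),\kappa^1)$, we have $|\zeta|\leq R_2/2$ on the discs and $|\det p_{\pi(z^1)}|\geq1/R_2$ on their boundaries. Both \eqref{base} and \eqref{close} apply to $(z^1,\kappa^1)$.

\emph{Step 3. A bound for $B$ with a small loss.} Choose a smooth function $\vartheta$ that vanishes on $(-\infty,0]$, has bounded second derivative, and satisfies $0\leq\vartheta'\leq1$ and $\vartheta(r)\geq r-1$. Define the weight
\[
\Phi=\Psi(z,\kappa)+\vartheta\big(\omega(\langle\im\zeta\rangle)-R_2\big)+R_2^2\,\vartheta\big(16(t(\zeta)-1)^2-1\big).
\]
Then $\phi_v\leq\Phi+S$. If $\phi_B-\Phi\geq-10$, then \eqref{upper} gives first $\omega(|\im\zeta|)\leq4R_2$, and then $|t(\zeta)-1|\leq3/4$. So Proposition \ref{prop:est} applies with any power $R_3\geq R_2^4$ of $M$, and gives
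\begin{equation}\label{lossy}
\phi_B\leq\Phi+S+2/R_3 .
\end{equation}

\emph{Step 4. Removal of the loss near a probe.} Fix one of the probes, with vector $\xi'$ and disc $\D$. Use $(X,\kappa,\xi)$ as coordinates, and let
\[
\mathcal D=\{X=(z^1,z^1),\ \kappa=\kappa^1,\ \xi=(\xi',a):\ a\in\D\}.
\]
Let $\partial\mathcal D$ be the subset where $a\in\partial\D$. By \eqref{close}, on $\mathcal D$ the symbols $p,q$ differ from $p_{\pi(z^1)},q_{\pi(z^1)}$ by $O(hR_2^2)$. We can therefore fix $R_3$ so large that:
\begin{itemize}
\item $\Phi=\Psi(z,\kappa)$ within distance $2/R_3$ of $\mathcal D$;
\item $\D\subset\{0<\re a<\re\kappa_n\}$ when $|\kappa-\kappa^1|\leq2/R_3$;
\item $|\det p|\geq1/(2R_2)$ within distance $2/R_3$ of $\partial\mathcal D$.
\end{itemize}
Put
\[
\Phi'=\Phi+\min\{\dist(\,\cdot\,,\mathcal D),\,2/R_3\},\qquad S'=\max\{S,\ \sup(\phi_B-\Phi')\}.
\]
We claim that
\begin{equation}\label{lossless}
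e^{w(\tau)(S'-S)}\leq R_2^N .
\end{equation}
Assume $S'>S$. By \eqref{lossy}, the supremum is attained within distance $2/R_3$ of $\mathcal D$. When the other coordinates are fixed there, $\Phi'$ is constant for $a\in\D$, and $\T B$ is holomorphic in $a$. By the maximum principle we may assume that $a$ is not in the interior of $\D$. The point then lies within $2/R_3$ of $\partial\mathcal D$, where $\|p^{-1}\|\leq R_2^N$. Apply Lemma \ref{lem:freeze} to $B$ with the weight $\Phi'+S'$ and to $v$ with the weight $\Phi'+S$, and use \eqref{far} for $\mathsf r$. This gives
\[
R_2^{-N}e^{w(\tau)S'}\leq C\varepsilon R_2^2\,e^{w(\tau)S'}+CR_2^2\,e^{w(\tau)S}.
\]
By \eqref{choice}, the first term on the right can be absorbed. This proves \eqref{lossless}.

\emph{Step 5. Conclusion.} On $\mathcal D$ we have $\T v=V_1$ and $E_{\Phi'+S}=|V_1|$. By \eqref{lossless}, $|\T B|\leq E_{\Phi'+S'}\leq R_2^N|V_1|$ there. Lemma \ref{lem:freeze}, \eqref{far} and \eqref{close} now give
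\[
\big|\T B-p_{\pi(z^1)}^{-1}q_{\pi(z^1)}V_1\big|\leq hR_2^N|V_1|\qquad\text{on }\partial\mathcal D .
\]
Multiply by $a^l$ and integrate over $\partial\D$. The holomorphic function $\T B$ contributes nothing. Doing this for each probe yields
\[
|\M(\pi(z^1),\kappa^1)V_1|\leq hR_2^N|V_1| .
\]
This contradicts \eqref{lower} and \eqref{choice}. Hence $0\notin\supp V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in\Omega$ with $\dist_g(x,\Sigma)<T/2$. Choose a path of length less than $T/2$ from a point of $\Sigma$ to $x$, lying in $\Omega$ except for its initial point. Multiply $g$ by a constant slightly larger than one and extend it. Then $\Gamma_j\geq|\xi|_g^2I$ near $\overline\Omega$, and the length is still less than $T/2$.

Push $\Sigma$ slightly outwards near the initial point. This gives a smooth domain $\widetilde\Omega\supset\Omega$ such that $\Omega_0=\widetilde\Omega\setminus\overline\Omega$ is nonempty and $\overline{\Omega_0}\cap\partial\Omega\subset\Sigma$. Redefine $\m_2$ to equal $\m_1$ on $\Omega_0$. By Lemma \ref{lem:bdry}, the result is smooth, and hence of class $\E^s$ in $\widetilde\Omega$.

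Prolong the path to $\gamma:[0,1]\to\widetilde\Omega$ with $\gamma(0)\in\Omega_0$ and $\gamma(1)=x$, keeping its length below some $T_0<T/2$. Let $\mathcal O_\sigma$ be the open Euclidean ball of radius $r$ about $\gamma(\sigma)$, and let $\mathcal N$ be the union of the concentric balls of radius $2r$. Take $r$ so small that $\overline{\mathcal N}\subset\widetilde\Omega$ and $\mathcal O_0\subset\Omega_0$, and that the length of $\gamma$ plus that of any radius of these balls is less than $T_0$.

Realize $A_j$ in $L^2(\widetilde\Omega,\rho_j\mathrm dx)$ with the Dirichlet condition, and put
\[
\mathsf S_j(t)=A_j^{-1/2}\sin(tA_j^{1/2}),\qquad\mathsf C_j(t)=\cos(tA_j^{1/2}).
\]
For $f\in C_c^\infty(\Omega_0)$ we have
\begin{equation}\label{same}
\mathsf S_1(t)f=\mathsf S_2(t)f\quad\text{in }\Omega_0,\qquad|t|<T .
\end{equation}
Indeed, for $t>0$ the trace of $\mathsf S_1(t)f$ on $\partial\Omega$ is smooth, is supported in $\Sigma$ and vanishes for small $t$. Replace this wave inside $\Omega$ by the solution for $\m_2$ with the same trace. The tractions agree on $\Sigma$ for $t<T$, so the resulting wave is $\mathsf S_2(t)f$. Negative times follow by oddness.

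Let $\mathcal R_j$ be the closed span of the $\mathsf S_j(t)f$ with $f\in C_c^\infty(\Omega_0)$ and $|t|<T/2$. Define $\mathcal R_j^0$ in the same way with $|t|<T_0$. The Blagoveshchenskii identity takes the form
\[
(\mathsf S_j(t)f,\mathsf S_j(t')f')=\frac12\int_{t-t'}^{t+t'}(\mathsf S_j(\sigma)f,f')\,\mathrm d\sigma .
\]
By \eqref{same}, the rule $U\mathsf S_1(t)f=\mathsf S_2(t)f$ defines a unitary map $U:\mathcal R_1\to\mathcal R_2$. Since $2\mathsf C_j(t)\mathsf S_j(t')=\mathsf S_j(t'+t)+\mathsf S_j(t'-t)$,
\begin{equation}\label{intertwine}
U\mathsf C_1(t)=\mathsf C_2(t)U\quad\text{on }\mathcal R_1^0,\qquad|t|<T/2-T_0 .
\end{equation}
If $f\perp\mathcal R_j^0$, then $\mathsf S_j(t)f=0$ in $\Omega_0$ for $|t|<T_0$, so $f=0$ in $\mathcal N$ by (UC). Therefore $L^2(\mathcal N)\subset\mathcal R_j^0$. Let $B$ be the kernel of $U-I$ on $\mathcal N\times\mathcal N$. Differentiating \eqref{intertwine} twice at $t=0$ gives hypothesis (1) of Proposition \ref{prop:local}.

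Let $\sigma_0\in[0,1]$ be the largest number such that $\m_1=\m_2$ in $O=\bigcup_{\sigma\leq\sigma_0}\mathcal O_\sigma$. Apply (UC) in $O$ to the difference of the two sides of \eqref{same}. This shows that
\begin{equation}\label{identity}
Uf=f\quad\text{in }O,\qquad f\in\mathcal R_1 .
\end{equation}
If $f$ is supported in $O$, then \eqref{identity} and $\|Uf\|=\|f\|$ imply $Uf=f$ everywhere. Hence hypothesis (2) holds with $\mathcal O=\mathcal O_{\sigma_0}$.

Let $x_0\in\partial\mathcal O_{\sigma_0}$ and let $\delta>0$ be small. Suppose that $f\in C_c^\infty(\mathcal N)$ vanishes within distance $2\delta$ of $x_0$. By finite speed of propagation, $\mathsf C_1(t)f$ vanishes within distance $\delta$ of $x_0$ for $|t|<t_1$, where $0<t_1<T/2-T_0$ is independent of $f$. By \eqref{intertwine} and \eqref{identity}, $\mathsf C_2(t)Uf$ vanishes on the part of this ball lying in $O$. By (UC), $Uf$ vanishes in a neighborhood of $x_0$ that is independent of $f$. Thus $(x_0,y)\notin\supp B$ for $y\neq x_0$. The same argument for $U^{-1}=U^*$ gives the other half of (3).

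By Proposition \ref{prop:local}, the media agree near every point of $\partial\mathcal O_{\sigma_0}$. This forces $\sigma_0=1$, and so $\m_1(x)=\m_2(x)$.
\end{proof}

\appendix
\section{Proof of lemmas}

\begin{proof}[Proof of Lemma \ref{lem:half}]
We use the surface impedance \cite{LB}, and take tangential strain and traction as variables, as in \cite{SM}. Since $\overline{u_{k,f}}=u_{-k,\bar f}$, we may assume that $v$ is real. The hypothesis holds for all $k$ by analyticity, and for all $x_n\geq0$ by translation.

Define $Z_j(k)$ by $(c_j\nabla u^j_{k,f})e_n=-Z_j(k)f$ at $x=0$. By Green's formula, $Z_j(k)$ is Hermitian and positive, with $Z_j(-k)=\overline{Z_j(k)}$, and
\[
\int_0^\infty(\m_2-\m_1)[u^1_{k,f},u^2_{-k,f'}]\,\mathrm dx_n=(Z_2(k)-Z_1(k))f\cdot f' .
\]
So in both cases $Z_1=Z_2=:Z$. The matrix $Z_0=Z(0)$ is real symmetric and positive.

Identify $\R^{n-1}$ with $e_n^\perp$. Write $f_T$ for the tangential part of $f$, and $\odot$ for the symmetrized tensor product. A strain can be written as $e=\alpha+b\odot e_n$ with $\alpha$ tangential. Let $\beta$ be the tangential block of $c_je$, and let $\sigma=(c_je)e_n$. Then $e\mapsto(\alpha,\sigma)$ is an isomorphism, and $c_je:e'=\beta:\alpha'+\sigma\cdot b'$. Hence
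\[
W^{(j)}\big((\alpha,\sigma),(\alpha',\sigma')\big)=\beta:\alpha'-b\cdot\sigma'
\]
is a symmetric bilinear form. If $e$ is parametrized using $c_1$, and $e'$ using $c_2$, the same formula shows that $(c_2-c_1)e:e'=W^{(2)}-W^{(1)}$. In both cases, therefore,
\[
\dot ce:e'=W_0(\alpha,\alpha')+H\alpha\cdot\sigma'+H\alpha'\cdot\sigma+L\sigma\cdot\sigma'
\]
with real $W_0,H,L$. Put $H_kf=H(k\odot f_T)$. The hypothesis becomes
\begin{multline}\label{star}
W_0(k\odot f_T,k\odot f'_T)-\ii H_kf\cdot\overline Zf'+\ii H_kf'\cdot Zf\\
+LZf\cdot\overline Zf'+\dot\rho\,f\cdot f'=0 .
\end{multline}

Let $y(k)=Z(k)e_n$. Its component $y_n$ is the energy of $u=u^1_{k,e_n}$. It is real, and $y_n\geq|k|/C$ by Korn's inequality. The quantity
\[
c_1e:\bar e+\rho_1|u|^2-2\re(\sigma\cdot\overline{\partial_nu})
\]
is the conserved Hamiltonian of the equation in $x_n$, so it is zero. At $x=0$ the strain is $b\odot e_n$ with $b=\partial_nu+\ii k$, and $\rho_1\Gamma_1(e_n)b=-y$. Consequently
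\begin{equation}\label{imag}
2\im(k\cdot y)=\rho_1-(\rho_1\Gamma_1(e_n))^{-1}y\cdot\bar y\neq0\qquad\text{for large }|k| .
\end{equation}

At $k=0$, \eqref{star} gives $L=-\dot\rho Z_0^{-2}$. With $f=f'=e_n$ it gives $\dot\rho(1-|Z_0^{-1}y|^2)=0$. Letting $|k|\to\infty$, we find $\dot\rho=0$ and $L=0$. Now take the terms of first order in $k$ at $k=0$, and separately take $f=e_n$. This gives
\begin{equation}\label{two}
H_kf\cdot Z_0f'=H_kf'\cdot Z_0f,\qquad H_kf'\cdot y(k)=0 .
\end{equation}
Since $H_ke_n=0$, the vector $Z_0H_kf$ is tangential. The form $\mathsf b(k,f,f')=Z_0H_kf\cdot f'$ is totally symmetric on $\R^{n-1}$.

Suppose that $\mathsf b\neq0$. Let $G$ be the tangential block of $Z_0^{-1}$, and let $k$ maximize $\mathsf b(k,k,k)$ subject to $G^{-1}k\cdot k=1$. Then $Z_0H_kk=\lambda G^{-1}k$ with $\lambda>0$, so $(H_kk)_T=\lambda k$. By \eqref{two}, $H_kk\cdot y(rk)=0$ for all $r>0$. The imaginary part of this identity contradicts \eqref{imag}. Hence $H=0$.

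Finally, $W_0(k\odot f,k\odot f')=0$ for all tangential $k,f,f'$. So $(W_0)_{ijk\ell}$ is symmetric in $(i,j)$ and antisymmetric in $(j,\ell)$. Such a tensor vanishes, and thus $v=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bdry}]
We pass to an elliptic problem with a large parameter, as in \cite{dHNZ}. Fix $0\leq\chi\in C_c^\infty(0,T/2)$, $\chi\neq0$. For $f_1\in C_c^\infty(\Sigma)$, the waves in the two media with boundary value $\chi(t)f_1$ have tractions bounded uniformly in $t>0$. These tractions agree on $\Sigma$ for $t<T$. Take Laplace transforms and use Green's formula. If $u_j$ solves $\Div(c_j\nabla u_j)=\lambda^2\rho_ju_j$ with boundary value $f_j\in C_c^\infty(\Sigma)$, then for $\lambda\geq1$
\begin{multline}\label{aless}
\Big|\int_\Omega(c_2-c_1)\nabla u_1:\nabla u_2+\lambda^2(\rho_2-\rho_1)u_1\cdot u_2\Big|\\
\leq Ce^{-\lambda T/2}\|f_1\|_{H^2}\|f_2\|_{H^2}.
\end{multline}

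Take $f_1=\chi_0e^{\ii\lambda k_0\cdot x}f$ and $f_2=\chi_0e^{-\ii\lambda k_0\cdot x}f'$, with $\chi_0\in C_c^\infty(\Sigma)$ and $k_0\in\R^n$. In boundary normal coordinates $(y,r)$ there is the usual boundary layer expansion
\[
u_1\sim e^{\ii\lambda k_0\cdot y}\sum_{l\geq0}\lambda^{-l}U_l(y,\lambda r),\qquad U_0(y,r)=\chi_0(y)e^{-r\mathsf N_1(k)}f .
\]
Here $k$ is the tangential part of $k_0$, and $\mathsf N_1$ belongs to $\m_1(y)$ and the tangent half-space. For $l\geq1$, $U_l$ solves a coercive ordinary differential system with zero boundary value and exponentially decaying right side. The remainder is controlled by the energy estimate. The solution $u_2$ has a similar expansion.

Suppose that $\m_2-\m_1=r^mv(y)+O(r^{m+1})$ along $\Sigma$, with $m\geq0$. Multiply \eqref{aless} by $\lambda^{m-1}$ and let $\lambda\to\infty$. Since $\chi_0$ is arbitrary,
\[
\int_0^\infty r^mv(y)[u^1_{k,f},u^2_{-k,f'}]\,\mathrm dr=0,\qquad y\in\Sigma .
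\]
Let $F$ be the matrix of the form $v(y)[u^1_{k,f},u^2_{-k,f'}]$ at $r=0$. The integral has matrix $m!\,\mathcal L^{-m-1}F$, where $\mathcal LF=\mathsf N_1(k)^TF+F\mathsf N_2(-k)$. So $F=0$. Lemma \ref{lem:half} gives $v=0$, by its second case if $m=0$ and by its first case if $m\geq1$. Induction on $m$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:probe}]
In Steps 1--4 we prove the following qualitative statement.

\smallskip
\noindent($*$)\quad For every $(\pi,\kappa^0)$ there is a system of probes, regular at $(\pi,\kappa^0)$, such that $\kappa_n\mapsto\det\M$ does not vanish identically near $\kappa_n^0$.
\smallskip

Write $J=\lambda OJ_1$ with $\lambda>0$, $O$ orthogonal and $J_1e_n=e_n$. Homogeneity removes $\lambda$, and an orthogonal transformation of the medium removes $O$. The matrix $J_1$ changes $\xi'$ linearly and shifts $a$ by an imaginary number. These operations respect the span of the regular probes, so we may assume $J=I$. By \emph{roots} we mean roots in $a$ of $\det p$, or of one of its factors, along \eqref{line}.

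\emph{Step 1. The roots are continuous.} Put $\Gamma_n=\Gamma(e_n)$. As $a\to\infty$,
\[
pB=a^2[\Gamma_n,B]+a(2\kappa_nB\Gamma_n+\ii H_1B+\ii BH_2)+O(1),
\]
with $H_1,H_2$ real symmetric. The map $B\mapsto[\Gamma_n,B]$ is self-adjoint for the Hilbert--Schmidt product. Let $E$ be its kernel. The compression to $E$ of the coefficient of $a$ has positive definite real part, so it is invertible. Hence $\det p$ has degree exactly $2n^2-\dim E$ in $a$, for all admissible $\xi'$ and $\kappa$. So the roots depend continuously on these parameters. Moreover,
\begin{equation}\label{nocross}
\begin{aligned}
&\text{if $\xi'=0$, no root has $\re a=\re\kappa_n$;}\\
&\text{if $\xi'=\kappa'$, no root has $\re a=0$.}
\end{aligned}
\end{equation}
In the first case $\eta$ would be imaginary, so $\Gamma(\eta)\leq0$. But $\Gamma(\xi)=a^2\Gamma_n$ has no eigenvalue in $(-\infty,0]$, so $p$ is invertible. The second case is symmetric.

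\emph{Step 2. The case $\kappa=e_n$.} For $\xi'=0$ the roots solve $a^2\lambda_i=(1-a)^2\lambda_j$, where the $\lambda_i>0$ are the eigenvalues of $\Gamma_n$. They are real and different from $0$ and $1$. Choose a disc $\D_0$ in the strip whose interior contains the roots in $(0,1)$. For $(\xi',\kappa)$ near $(0,e_n)$, all roots in the closed strip lie inside $\D_0$.

Suppose that, at $\kappa=e_n$, all probes with disc $\D_0$ and small $\xi'$ vanish at $v$. They are holomorphic in $\xi'$. Therefore $p^{-1}qv$ has no pole in $\D_0$ for small \emph{real} $\xi'$ either.

Let $\vartheta\in\R^{n-1}$ be small. Write $\Gamma(\vartheta,\alpha)-I=\alpha^2\Gamma_n+\alpha H-G$, where $H$ is symmetric and $G>0$. The analytic continuation $\mathsf N=\mathsf N(\ii\vartheta)$ satisfies $\Gamma_n\mathsf N^2+H\mathsf N=G$. So it is similar to the restriction to $\{(\mathsf Nf,f)\}$ of
\[
\begin{pmatrix}\Gamma_n&0\\0&G\end{pmatrix}^{-1}\begin{pmatrix}-H&G\\G&0\end{pmatrix}.
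\]
Hence it is diagonalizable with real eigenvalues, and these are positive by continuity. An eigenvector $f$ with eigenvalue $\alpha$ satisfies $\Gamma(\vartheta,\alpha)f=f$. Take likewise an eigenvector $f'$ of $\mathsf N(-\ii\vartheta)$, with $\Gamma(-\vartheta,\alpha')f'=f'$.

At $\xi=(\vartheta,\alpha)/(\alpha+\alpha')$ and $\eta=e_n-\xi$ we have $f^T(pB)f'=0$ for every $B$, and $\xi_n\in\D_0$. The absence of poles gives $f^T(qv)f'=0$. This says that $v[u_{k,f},u_{-k,f'}]=0$ for $k=\ii\vartheta$. By linearity it holds for all $f,f'$, and by analyticity for small real $k$. Lemma \ref{lem:half} gives $v=0$.

Thus finitely many probes with disc $\D_0$ and small $\xi'$ have no common zero other than $v=0$. By continuity the same is true for $\kappa$ near $e_n$.

\emph{Step 3. Factorization.} Fix $\kappa'=(\kappa^0)'$. Factor $\det p(\xi,\kappa-\xi)$, as a polynomial in $\xi$ over the algebraic closure of $\C(\kappa_n)$, into powers $\Pi_\nu^{m_\nu}$ of distinct irreducible polynomials. By the Bertini--Noether theorem, the specializations of the $\Pi_\nu$ are irreducible for all but finitely many $\kappa_n$. Enlarge this finite set so that, outside it, the $\Pi_\nu$ are pairwise coprime, have constant degree in $a$ and have locally holomorphic coefficients. Remove from the right half-plane the horizontal half-lines running to the left from this set. On the remaining dense, simply connected domain $\mathcal U$ the coefficients are single valued. By Step 1, the roots of each $\Pi_\nu$ are continuous.

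Let $n_\nu^+$ be the number of roots of $\Pi_\nu$ with $\re a>0$ when $\xi'=\kappa'$. Let $n_\nu^-$ be the number with $\re a>\re\kappa_n$ when $\xi'=0$. By \eqref{nocross}, both are constant on $\mathcal U$. Call $\Pi_\nu$ \emph{reflected} if $n_\nu^+\neq n_\nu^-$. Let $\Pi$ be the product of the $\Pi_\nu^{m_\nu}$ over the reflected factors.

Take $\kappa_n$ large and real, so that $\kappa/\kappa_n$ is close to $e_n$. By homogeneity and Step 2, $n_\nu^+-n_\nu^-$ is the number of roots of $\Pi_\nu$ in $\kappa_n\D_0$, for all small $\xi'/\kappa_n$. So only reflected factors have such roots, and Step 2 shows that
\begin{equation}\label{divide}
\Pi\text{ divides }\operatorname{adj}(p)\,qv\quad\Longrightarrow\quad v=0 .
\end{equation}
The equation $\operatorname{adj}(p)qv=\Pi Q$ is a finite linear system for $v$ and the coefficients of the matrix polynomial $Q$, and it depends holomorphically on $\kappa_n$. It has only the zero solution at one point of $\mathcal U$. Hence \eqref{divide} holds outside a discrete subset of $\mathcal U$.

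\emph{Step 4. Every reflected factor is detected.} By \eqref{nocross}, there is $0<\delta<\frac12\re\kappa_n^0$ such that for $\kappa_n$ near $\kappa^0_n$ no root at $\xi'=0$ has $|\re(a-\kappa_n^0)|\leq\delta$, and no root at $\xi'=\kappa'$ has $|\re a|\leq\delta$. Let
\[
\mathcal K=\{(\xi',a):\ \xi'\text{ lies on the segment }[0,\kappa'],\ \ \delta\leq\re a\leq\re\kappa_n^0-\delta\}.
\]
For $\kappa_n\in\mathcal U$ near $\kappa_n^0$, each reflected factor has a zero in $\mathcal K$. Otherwise the number of its roots to the right of this closed strip would be constant along the segment. That number is $n_\nu^-$ at one end and $n_\nu^+$ at the other.

At $\kappa^0$, the zeros of $\det p$ in $\mathcal K$ form a compact set. Cover it by finitely many sets $\mathcal W_i\times\operatorname{int}\D_i$, with $\mathcal W_i$ open in $\ii\R^{n-1}$. We can arrange that, for all $\kappa_n$ in a disc about $\kappa_n^0$, these sets still cover the zeros in $\mathcal K$, and all probes with $\xi'\in\mathcal W_i$ and disc $\D_i$ are regular. Choose $\kappa_n\in\mathcal U$ in this disc for which \eqref{divide} holds.

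Suppose that all these probes vanish at $v$. Each reflected $\Pi_\nu$ has a root in some $\D_i$ for an open set of $\xi'\in\mathcal W_i$. If $\Pi_\nu$ divided the reduced denominator of an entry of $p^{-1}qv$, its resultant in $a$ with the numerator would be a nonzero polynomial in $\xi'$. Then one of these roots would be a pole, which is excluded. So $\Pi$ divides $\operatorname{adj}(p)qv$, and $v=0$. We can therefore select $\dim\V$ of these probes with $\det\M\neq0$ at $\kappa_n$. This proves ($*$).

\emph{Step 5. Uniformity.} We use three facts from \cite{BCR}. Sets defined from semialgebraic sets by first order formulas are semialgebraic. The number of connected components is bounded in a semialgebraic family. A positive semialgebraic function of $R$ is at least $R^{-N}$ for some $N$ and all large $R$.

The forms \eqref{probe} are sums of residues of rational functions. So $\det\M$ and its $\kappa_n$-derivatives are semialgebraic functions of $\pi$, $\kappa$ and the probes, and they are continuous where the probes are regular. If $\kappa_n\mapsto\det\M$ has a zero of finite order $j$, then some level set of this function has at least $j$ isolated points. Hence $j\leq j_0$ for some $j_0=j_0(n)$.

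Let $\epsilon(R)$ be the supremum of the $\epsilon\in(0,1]$ for which the conclusion of the lemma holds, with $\epsilon$ in place of $R^{-N}$, for all $(\pi,\kappa)$ in the stated compact set. By ($*$), continuity and compactness, $\epsilon(R)>0$. This function is semialgebraic, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scale}]
Let $\Delta$ be the convex hull of the vectors $e_j$, $j\in I$. Put $\hat u(\zeta)=\langle u,e^{-\zeta\cdot Y}\rangle$ and
\[
F(r)=\sup_{\theta\in\Delta,\ k\in\R^d}\big(\log|\hat u(r\theta+\ii k)|-w(|k|)\big),\qquad r\geq0 .
\]
By the Paley--Wiener--Schwartz theorem, $\hat u$ is polynomially bounded on this set. So $F(r)\leq C\log(2+r)$ and $\log|\hat u(\ii k)|\leq C+\frac14w(|k|)$.

The function $z\mapsto\log|\hat u(z\theta+\ii k)|$ is subharmonic in $0\leq\re z\leq4\tau$. We estimate it at the real point $z=r$ by its boundary values, using $w(|k+y\theta|)\leq w(|k|)+w(\tau)+\varepsilon|y|$. The integral of $|y|$ against harmonic measure is at most $C\tau$. For $0\leq r\leq4\tau$ we obtain
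\begin{equation}\label{three}
\log|\hat u(r\theta+\ii k)|\leq\frac r{4\tau}F(4\tau)+\Big(\frac14+\frac{3r}{16\tau}\Big)w(|k|)+Cw(\tau).
\end{equation}

Put $\gamma_j=4^{-j}F(4^j)$. By \eqref{three}, $F(r)/r\leq\gamma_{j+1}+Cj^{-s'}$ for $4^j\leq r\leq4^{j+1}$. In particular $\gamma_j\leq\gamma_{j+1}+Cj^{-s'}$. Since $s'>1$, the sequence $\gamma_j$ has a limit $\gamma\leq0$.

Suppose that $\gamma<0$. Then $F(r)\leq\gamma r/2$ for large $r$. For $a\in\E^s$ supported in $|Y|<|\gamma|/4$,
\[
\langle u,a\rangle=(2\pi)^{-d}\int\hat u(r\theta+\ii k)\Big(\int a(Y)e^{(r\theta+\ii k)\cdot Y}\mathrm dY\Big)\mathrm dk .
\]
By \eqref{PW} this tends to zero as $r\to\infty$. Such functions $a$ are dense among test functions on that ball, which contradicts $0\in\supp u$. Hence $\gamma=0$.

Since $\sum1/j=\infty$, there are infinitely many $j$ with $\gamma_{j+1}-\gamma_j\leq1/j$. For these $j$ take $\tau=4^j$ and $\delta_\tau=-\gamma_j$. Then $\tau/j=o(Mw(\tau))$. So \eqref{three} with $r\leq2\tau$ gives \eqref{upper} for $\hat u(\tau\zeta)$, even with $o(M)$ in place of $M$. The formula
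\[
\T u(X,\zeta)=(2\pi\tau)^{-d/2}\int\hat u(\tau\zeta+\ii k)\,e^{\ii k\cdot X-|k|^2/2\tau}\,\mathrm dk
\]
transfers this bound to $\T u$, at the cost of a factor $e^{Cw(\tau)}$.

Finally, there is $\zeta\in\mathcal Z$ with $t(\zeta)=1$ and $|\hat u(\tau\zeta)|\geq\frac12e^{-\tau\delta_\tau+w(\tau|\im\zeta|)}$. By the upper bound, $|\zeta|\leq\tau$. We have $\hat u(\tau\zeta)=(\tau/2\pi)^{d/2}\int\T u(X,\zeta)\,\mathrm dX$, and by \eqref{far} the points with $\dist(X,\supp u)\geq1$ contribute $O(e^{-\tau/5})$. Hence $|\T u(X,\zeta)|\geq C^{-1}\tau^{-d/2}|\hat u(\tau\zeta)|$ for some $X$. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:freeze}]
Fix $(X,\zeta)$ and consider the entire function
\[
H(k)=\T\big(e^{\ii k\cdot(Y-X)}u\big)(X,\zeta)\big/E_\Phi(X,\zeta).
\]
For $k=k_1+\ii k_2$, completing the square and using \eqref{weight} give
\[
\begin{split}
|H(k)|&=e^{|k_2|^2/2\tau}\,\big|\T u(X-k_2/\tau,\ \zeta-\ii k_1/\tau)\big|\big/E_\Phi(X,\zeta)\\
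&\leq\exp\big(|k_2|^2/2\tau+C\varepsilon|k_2|+C\min\{\varepsilon|k_1|,w(|k_1|)\}\big).
\end{split}
\]
So $|H|\leq C$ on the complex ball $|k|\leq2/\varepsilon$. Use Cauchy's estimate for $|k|\leq1/\varepsilon$, and the displayed bound for larger $k$. This gives
\[
|H(k)-H(0)|\leq C\varepsilon|k|e^{Cw(|k|)},\qquad k\in\R^d .
\]
By Fourier inversion and \eqref{PW}, every compactly supported $a\in\E^s$ satisfies
\begin{equation}\label{mult}
|\T(au)-a(X)\T u|\leq C\varepsilon E_\Phi .
\end{equation}
Write $\mathsf P=\sum\partial^\alpha a_\alpha$ and move the derivatives onto the exponential. Then $\tau^{-|\alpha|}\partial^\alpha$ becomes multiplication by $(\zeta+Y-X)^\alpha$, plus $\tau^{-1}$ times a polynomial in $\zeta+Y-X$ of lower degree with bounded coefficients. Apply \eqref{mult} to the functions $(Y-X)^\beta a_\alpha(Y)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:push}]
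For $j=0$ take $\psi=0$. Let $j\geq1$, and put $D_1=\partial_z^{j-1}D$ and $r=R^{-5}$. We first move the maximum to a point where $|D_1|\geq r/4R$. If this already holds at $(y_0,z_0)$, take $\psi_1=0$.

Otherwise Taylor's formula gives $|D_1|\geq r/2R$ on the circle $y=y_0$, $|z-z_0|=r$. By subharmonicity, some point of this circle has $f\geq\max f-Rr^2$. Choose smooth functions $\chi$ on $\R^{d'}\times\C$ and $\vartheta$ on $\C$, with values in $[0,1]$, as follows. The function $\chi$ is supported in the unit ball and equals one near $0$. The function $\vartheta$ vanishes on the unit disc and equals one outside the disc of radius $2$. Put
\[
\psi_1=2Rr^2\,\chi\big(2R(y-y_0,z-z_0)\big)\,\vartheta(4RD_1/r).
\]
Then $\max(f+\psi_1)\geq\max f+Rr^2$. So the maximum is attained where $\psi_1>0$. Such a point lies within $1/2R$ of $(y_0,z_0)$ and has $|D_1|\geq r/4R\geq R^{-7}$. Moreover
\[
0\leq\psi_1\leq2R^{-9},\qquad|\nabla\psi_1|\leq CR^{-2},\qquad|\nabla^2\psi_1|\leq CR^5 .
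\]
Hence the hypotheses hold at the new maximum point with $(f+\psi_1,\,j-1,\,R^7)$ in place of $(f,\,j,\,R)$, and the new box is contained in $\mathcal B$. Perform this step $j$ times, and let $\psi$ be the sum of the functions obtained.
\end{proof}

\end{document}
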